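# Exact Equal-Weight Cubature at Monte Carlo Efficiency Using Coupled Brownian Motions

Claude

*Autonomous unpublished manuscript*

## Abstract

Independent sampling gives error bounds for every integrand but integrates nothing beyond constants exactly. Designs integrate a chosen space exactly but offer no protection outside it. We show that both guarantees can be had at once, with equal weights, on every homogeneous space of a compact connected Lie group. For any invariant function space of dimension $M$, we construct $N=M(\log M)^{1/2+o(1)}$ random nodes, each uniformly distributed, that integrate the space exactly. For every square-integrable function, the variance is at most $1+\eta$ times that of independent sampling with optimal control variates. The Chernoff bounds of independent sampling also hold, with $N$ replaced by $N/(1+\eta)$. The constants do not depend on the group, its dimension, or the frequencies involved.

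## 1 Introduction

We construct random cubature rules that have equal weights and are exact on a prescribed function space. For all other integrands, they are essentially as accurate as an independent sample from which that space has been regressed out.

A set of points whose plain average reproduces the integral of every function in a given space is called a design. Seymour and Zaslavsky (1984) proved that designs exist on path-connected spaces. Bondarenko, Radchenko and Viazovska (2013) found designs of optimal order for polynomials on a fixed sphere. Etayo, Marzo and Ortega-Cerdà (2018) and Gariboldi and Gigante (2021) extended this to other manifolds. These results concern all functions up to a given degree, with constants that depend on the manifold. For an arbitrary invariant space of dimension $M$ on a homogeneous space, Kane (2015) obtained $O(M^2)$ points and conjectured $O(M)$. None of these constructions provides a variance bound for general square-integrable functions.

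Random methods control such functions, but usually obtain exactness through unequal weights. The rule of Ermakov and Zolotukhin (1960) and regression control variates (Portier and Segers, 2019) use weights of either sign. Neumayer, Schäfer and Ullrich (2026) use positive weights on random nodes. Randomized quasi-Monte Carlo keeps the weights equal, at a price in robustness. A shifted lattice rule can have $N$ times the Monte Carlo variance. For scrambled nets the ratio is bounded in terms of the dimension and the quality of the net (Owen, 1997). The same tension between balance and robustness arises in survey sampling and experimental design (Deville and Tillé, 2004; Harshaw et al., 2024).

This leaves open a randomized form of Kane's problem. Can nearly $M$ equally weighted nodes be exact on an arbitrary invariant space and still retain the accuracy of independent sampling for everything else? We answer this affirmatively.

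Our approach moves the nodes as correlated Brownian motions and draws on discrepancy theory. Constrained Brownian walks go back to Lovett and Meka (2015). Saunderson et al. (2012) showed that a subspace of small leverage lies in the kernel of a correlation matrix. We damp the noise in selected directions using a form of the affine spectral independence of Bansal and Jiang (2025). We track eigenvalues with a receding barrier, as in Batson, Spielman and Srivastava (2012) and Bansal (2026). Making a resolvent a martingale is familiar from random matrix theory (von Soosten and Warzel, 2019).

Our contributions are the following:

1. We construct unbiased equal-weight rules that are exact on any invariant space of dimension $M$, with $M(\log M)^{1/2+o(1)}$ nodes.
2. We bound the variance of every integrand by $1+\eta$ times its optimal control-variate variance. The constant $1$ is optimal.
3. We prove an exponential moment inequality that transfers the Chernoff bounds of independent sampling to these rules.

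We do not reach a linear number of nodes, and so we do not prove Kane's conjecture.

## 2 Setup

### 2.1 Nodes and integrands

Let $G$ be a compact connected Lie group acting transitively on a compact space $\mathcal X$, with invariant probability measure $\mu$. Let $\mathcal V$ be a $G$-invariant space of continuous real functions that contains the constants and has dimension $M+1\ge2$. For $f\in L^2(\mu)$, write $f_{\mathcal V}$ for its orthogonal projection onto $\mathcal V$. Given nodes $x_1,\dots,x_N$, which may coincide, we estimate $\mu(f)=\int f\,d\mu$ by
$$\widehat\mu(f)=\frac1N\sum_{i=1}^N f(x_i).$$
Our benchmark is $\|f-f_{\mathcal V}\|_2^2/N$. This is the variance under independent sampling when the best control variate from $\mathcal V$ is known.

### 2.2 Illustration of the problem

Take the circle, and let $\mathcal V$ be spanned by the constants and by $\cos n_j\theta$ and $\sin n_j\theta$ for arbitrary positive integers $n_j$. A randomly rotated regular $N$-gon is exact precisely when $N$ divides no $n_j$. A single highly divisible frequency therefore rules out every polygon of moderate size. Even when the polygon is exact, it estimates the mean of $\sqrt2\cos N\theta$ with variance $1$ instead of $1/N$. Independent nodes have no such bad integrands, but they do not give an exact rule. The rule below has neither defect, and its size does not depend on the magnitudes of the $n_j$.

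## 3 Algorithm

By pulling functions back to the group, we may assume $\mathcal X=G$. Let $\varphi:G\to\mathbb R^M$ list an orthonormal basis of the mean-zero functions in $\mathcal V$. Then $\varphi(gx)=\rho(g)\varphi(x)$ for an orthogonal representation $\rho$. Exactness means that $S=\sum_i\varphi(x_i)$ vanishes.

Fix a bi-invariant metric and an orthonormal basis $\xi_1,\dots,\xi_d$ of the Lie algebra, viewed as generators of left translations. Set
$$A_a=d\rho(\xi_a),\qquad \Lambda=-\tfrac12\sum_aA_a^2,\qquad \psi_a(x)=(2N\Lambda)^{-1/2}A_a\varphi(x).$$
The matrix $\Lambda$ commutes with $\rho$. It is positive definite because $G$ is connected and $\rho$ has no fixed vector. Let $J$ be the $M\times Nd$ matrix with columns $\psi_a(x_i)$, which is the normalized Jacobian of $S$. Put $B=JJ^\top$.

The nodes move for a long time $T$. We index the process by the remaining time $\tau=T-t$. An eigenspace of $\Lambda$ with eigenvalue $\lambda$ is *active* when $\lambda\tau\le L:=5\log N$. Let $\mathsf A$ be the projection onto the active eigenspaces, and put $J_\tau=\mathsf AJ$.

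**Algorithm 1: Construction of the nodes.**

1. **Start.** Place all nodes at the identity and set $\tau=T$.
2. **While** $\tau>0$:
   - **Balance.** Let $\Pi$ be the projection onto the row space of $J_\tau$.
   - **Damp.** Let $Q=(I+\mathcal K/\theta)^{-1}$, with $\mathcal K$ and $\theta$ as in Appendix B.
   - **Rescale.** Choose a block-diagonal $D\succ0$ such that, for $\sigma=(I-\Pi)QD^{1/2}$, every diagonal $d\times d$ block of $\sigma\sigma^\top$ is the identity.
   - **Move.** With $\Xi$ a standard Brownian motion in $\mathbb R^{Nd}$, let $dW=\sigma\,d\Xi$ and $dx_i=\sum_a\xi_a(x_i)\circ(dW_{ia}+v_{ia}\,dt)$. The small drift $v$ is given in Appendix B.
3. **Check.** If the run fails in the sense of Appendix B, restart it.
4. **Return** $\gamma x_1,\dots,\gamma x_N$, with $\gamma$ Haar distributed and independent of the run.

The two matrices $\Pi$ and $D$ play complementary roles. The projection keeps all noise out of the active moments. The rescaling makes each node a Brownian motion up to a negligible drift, so the active moments decay deterministically. Meanwhile the joint covariance stays below $(1+O(\eta))I$, which is what preserves the accuracy of independent sampling.

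## 4 Theoretical properties of the rule

### 4.1 Exactness and variance

Throughout, we assume $0<\eta\le1$, $N\ge16$ and
$$M\le\frac{c\,\eta^2N}{\sqrt{\log N}\,(\log\log N)^2},\tag{1}$$
where $c>0$ is a small absolute constant.

**Theorem 1 (Exactness and variance).** *Under (1), there are random nodes $x_1,\dots,x_N$, each with law $\mu$, such that almost surely $\widehat\mu(f)=\mu(f)$ for all $f\in\mathcal V$, and*
$$\operatorname{Var}\widehat\mu(f)\le(1+\eta)\,\frac{\|f-f_{\mathcal V}\|_2^2}{N}\qquad\text{for all }f\in L^2(\mu).$$

For fixed $\eta$, condition (1) holds once $N\ge C_\eta M\sqrt{\log M}\,(\log\log M)^2$, for $M\ge16$. Order $M$ nodes are necessary in general, as trigonometric polynomials show. The variance constant is also essentially optimal.

**Proposition 2 (Optimality of the constant).** *If $N$ random nodes, each with law $\mu$, satisfy $\operatorname{Var}\widehat\mu(f)\le a\|f-f_{\mathcal V}\|_2^2/N$ for all $f\in L^2(\mu)$, then $a\ge1$.*

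The main difficulty in Theorem 1 is to keep the active part of $B$ well conditioned at all times and scales. The usual matrix concentration inequality would require $N$ of order $M\log M$. We instead follow a resolvent that is an exact martingale. We show that it stays bounded on the few vectors associated with each node, and we use $Q$ to suppress its fluctuations. The proof is in Appendix C.

### 4.2 Tail bounds

The same nodes satisfy an inequality that mimics independence.

**Theorem 3 (Exponential moments).** *The nodes of Theorem 1 can be chosen so that, with $q=1/(1+\eta)$, every bounded measurable $g$ satisfies*
$$\mathbb E\exp\Big\{q\sum_{i=1}^Ng(x_i)\Big\}\le\Big(1+\frac1N\Big)\Big(\int e^g\,d\mu\Big)^{qN}.$$

By exactness, $\widehat\mu(f)-\mu(f)$ is unchanged when an element of $\mathcal V$ is subtracted from $f$. Markov's inequality therefore gives, for bounded $f$ and $s>0$,
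$$\mathbb P\{\widehat\mu(f)-\mu(f)\ge s\}\le\Big(1+\frac1N\Big)\exp\Big\{-\frac N{1+\eta}\sup_{u\ge0,\ w\in\mathcal V}\Big[us-\log\int e^{u(f-w)-u\mu(f-w)}d\mu\Big]\Big\}.$$
In particular, the inequalities of Hoeffding and Bernstein apply to any residual $f-w$ with effective sample size $N/(1+\eta)$.

## 5 Application to periodic integrands

Let $\mathcal X$ be a torus of any dimension, and let $a_k=a_{-k}>0$ be Fourier weights. Consider the real functions with $\sum_k|\hat f(k)|^2/a_k^2\le1$. Let $\Omega$ be any symmetric set of $M$ nonzero frequencies, such as a weighted hyperbolic cross. If (1) holds with $\eta=1$, Theorem 1 gives an unbiased equal-weight rule that is exact on $\Omega$ and has root mean squared error at most
$$\sqrt{2/N}\ \sup_{k\notin\Omega\cup\{0\}}a_k$$
over this class. No constant depends on the dimension or the weights. If the smoothness assumption is wrong, the same rule still has at most twice the Monte Carlo variance.

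## 6 Discussion

Exactness on an invariant space need not be paid for with unequal weights or with vulnerability to other integrands. A nearly linear number of nodes delivers exactness together with the variance and tail bounds of independent sampling.

Three questions remain. First, we do not know whether the factor $\sqrt{\log N}\,(\log\log N)^2$ in (1) is needed. Removing it would imply Kane's conjecture for compact connected groups. Second, Algorithm 1 runs in continuous time, and we have not analyzed a numerical discretization. Finally, we use homogeneity to give all nodes the same leverage and the same variance profile. It would be useful to know what can replace it on general manifolds.

# Appendices

## A Notation and preliminary facts

### A.1 Parameters

Replacing $\eta$ by $\eta/20$, we assume $\eta\le1/20$ and prove both theorems with $1+8\eta$ in place of $1+\eta$. For Theorem 3, the original exponent then follows from Jensen's inequality.

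Let $\ell=\log N$, and let $n_0$ be the power of two in $[32L,64L)$. Put
$$K=\lceil\log_2(n_0\ell)\rceil+1,\qquad \delta=\frac{c_0}K,\qquad \varepsilon=\frac{c_1\eta^2\delta^2}{\sqrt\ell},\qquad b_0=\frac{\delta^2}{400\,\ell},\qquad b_1=8\varepsilon.$$
Here $c_0$ is a small absolute constant, and $c_1$ is a much smaller one. The letter $C$ denotes absolute constants that do not depend on them.

Since $K\le C\log\log N$, condition (1) gives $M/N\le\varepsilon$. As $M\ge1$, we may assume that $N$ is large, that $\eta\ge N^{-1/2}$ and that $\delta\ge1/N$. Adapting the basis $\xi_a$ to the kernel of $d\rho$, we also assume that at most $M^2$ of the $A_a$ are nonzero.

We write $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms. The matrix $e_i\in\mathbb R^{Nd\times d}$ selects the coordinates of node $i$.

### A.2 The heat semigroup on matrices

Let $P_h$ be the heat semigroup on $G$, with generator $\frac12\sum_a\xi_a^2$. On symmetric matrices, define
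$$\mathcal LY=\tfrac12\sum_a[A_a,[A_a,Y]]=\sum_aA_aYA_a^\top-\Lambda Y-Y\Lambda,\qquad \mathcal P_h=e^{h\mathcal L}.$$
The map $\mathcal P_h$ averages $\rho(g)Y\rho(g)^\top$ over the heat kernel. It therefore preserves positivity and trace, contracts the operator norm, and commutes with conjugation by $\rho$. The operator $\mathcal L$ is self-adjoint and nonpositive for the Frobenius inner product.

Put $H(x)=\sum_a\psi_a(x)\psi_a(x)^\top$, so that $B=\sum_iH(x_i)$. Since $\int\varphi\varphi^\top d\mu=I$ and $|\varphi|^2=M$,
$$H(gx)=\rho(g)H(x)\rho(g)^\top,\qquad \operatorname{tr}H(x)=M/N\le\varepsilon,\qquad\int H\,d\mu=I/N.$$

**Lemma 4 (Smoothing).**

1. *The quantity $r(h)=\sum_a\|[A_a,\mathcal P_hH(x)]\|_F^2$ is positive and does not depend on $x$, and $\int_0^\infty r(h)\,dh\le\varepsilon^2$.*
2. *If $Y$ is supported on eigenspaces of $\Lambda$ with eigenvalues at most $\lambda$, then $\|Y-\mathcal P_hY\|\le4h\lambda\|Y\|$.*
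3. *For $s\ge s'>0$, we have $\|\mathcal P_sY-\mathcal P_{s'}Y\|\le2\ell\,\frac{s-s'}{s'}\|Y\|$.*

*Proof.* We have $r(h)=-\frac d{dh}\|\mathcal P_hH(x)\|_F^2$. This norm does not depend on $x$ and is at most $\varepsilon$. If $r(h)=0$, then $H$ is constant and equals $I/N$. That is impossible, because $H(x)\Lambda^{1/2}\varphi(x)=0$ by the skew-symmetry of the $A_a$.

Part 2 follows from $\|\mathcal LY\|\le4\lambda\|Y\|$.

Part 3 uses the interpolation argument of Stein (1970). Take $\|Y\|\le1$ and a unit vector $u$. The entire function $p(z)=u^\top(e^{z\mathcal L}Y)u$ is bounded by $\sqrt N$ on $\operatorname{Re}z\ge0$ and by $1$ on the positive axis. The two-constants theorem in each quadrant gives $|p(z)|\le N^{|\arg z|/\pi}$. Thus $|p|\le\sqrt e$ on the disc $|z-s|\le s/\ell$, and Cauchy's estimate gives $|p'(s)|\le2\ell/s$. ∎

### A.3 Martingale inequalities

If $Y_j$ are symmetric, $R\succeq0$ and $0\preceq P\preceq aI$, then
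$$\sum_{j,k}P_{jk}Y_jRY_k\preceq a\sum_jY_jRY_j.\tag{S1}$$
If $E$ is a continuous symmetric $M\times M$ martingale starting at zero, with $\langle E\rangle=\int(dE)^2\preceq\nu I$, then
$$\mathbb P\{\sup\|E\|\ge s\}\le2Me^{-s^2/(2\nu)}.\tag{S2}$$
This is the continuous form of the matrix Freedman inequality (Tropp, 2011). It holds because $\operatorname{tr}\exp(uE-u^2\langle E\rangle/2)$ is a supermartingale for every real $u$. We also use the scalar bound: a continuous local martingale starting at zero reaches $s$ before its quadratic variation exceeds $\nu$ with probability at most $e^{-s^2/(2\nu)}$.

## B Specification of the process

All stochastic integrals are taken in forward time $t$. We choose $T$ to be a power of two so large that:

- no eigenspace is active at $\tau=T$;
- $\|\mathcal P_hB-I\|\le\delta$ for every configuration and every $h\ge T/n_0$;
- the heat kernel at time $T$ is at most $1+N^{-3}$;
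- $\|P_Tf\|_2\le N^{-2}\|f\|_2$ whenever $\mu(f)=0$.

### B.1 Windows and martingales

A *window* $\alpha=(k,n)$, with $k\in\mathbb Z$ and $3\le n\le n_0$, is an interval $I_\alpha=((n-1)2^k,n2^k]$ contained in $(0,T]$. Its *level* is $k$ and its *horizon* is $z_\alpha=(n-2)2^k$. We add one window $\alpha=\infty$, with $I_\infty=(0,T]$ and $z_\infty=0$. Each $\tau$ lies in at most $K$ windows, which we call *open*.

For $\tau\in I_\alpha$, put $h=\tau-z_\alpha$ and $r=r(h)$, and define
$$C_i=\mathcal P_hH(x_i),\qquad X_{ia}=[A_a,C_i],\qquad B_\alpha=\sum_iC_i.$$
For $b\in\{b_0,b_1\}$, define
$$\Gamma_i=C_i(b+C_i)^{-1},\qquad X'_{ia}=(I-\Gamma_i)X_{ia},\qquad Z_{ia}=X'_{ia}(I-\Gamma_i),$$
$$F_{ia}=X_{ia}-Z_{ia}=\Gamma_iX_{ia}+X'_{ia}\Gamma_i.$$
The matrices $X'_{ia}$, $Z_{ia}$ and $F_{ia}$ have Frobenius norm at most $\|X_{ia}\|_F$, as one sees in an eigenbasis of $C_i$. We add a superscript $b$ when needed. Each window carries three martingales, started at zero when it opens:
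$$E_\alpha^{b}=\int\sum_{i,a}F^b_{ia}\,dW_{ia}\quad(b=b_0,b_1),\qquad E_\alpha^\flat=\int\sum_{i,a}Z^{b_0}_{ia}\,dW_{ia}.$$

A run *fails* at the first time that one of these martingales has norm $5\delta$ or that $\|\mathsf A(B-I)\mathsf A\|\ge1/2$. Before failure, $J_\tau J_\tau^\top\succeq1/2$ on the active space. Hence $\operatorname{tr}(e_i^\top\Pi e_i)\le2\varepsilon$.

### B.2 Resolvents and damping

Put $\sigma'=QD^{1/2}$ and $dW'=\sigma'\,d\Xi$, so that $dW=dW'-\Pi\,dW'$. For each window, each $b$ and each sign $s=\pm1$, we run a symmetric matrix $R$ that starts at $I$ when the window opens. Define
$$m_i=\max\Big\{\|R\Gamma_i\|,\ \Big(r^{-1}\sum_a\|RX_{ia}\|_F^2\Big)^{1/2},\ \Big(r^{-1}\sum_a\|RX'_{ia}\|_F^2\Big)^{1/2}\Big\}.$$
With $\chi_i=\min\{1,(10-m_i)_+\}$ and $\bar F_{ia}=s\chi_iF_{ia}/\delta$, the matrix $R$ evolves by
$$dR=-\sum_{i,a}R\bar F_{ia}R\;dW'_{ia}.\tag{S3}$$

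Let $\mathcal T$ be the linear map from $\mathbb R^{Nd}$ to matrices, with the Frobenius norm, given by
$$\mathcal Ty=\delta r^{-1/2}\sum_{i,a}y_{ia}R\bar F_{ia}R.$$
Since $RFR=(R\Gamma)(XR)+(RX')(\Gamma R)$, the cutoff ensures that $\|\mathcal Te_i\|_F^2\le4\cdot10^4$. Summing over the at most $4K$ resolvents of open windows, set
$$\mathcal K=\Pi/\varepsilon+\sum\mathcal T^\top\mathcal T,\qquad\kappa=2+16\cdot10^4K,\qquad\theta=\kappa/\eta^2.$$
Then $\operatorname{tr}(e_i^\top\mathcal Ke_i)\le\kappa$. The definitions of the parameters give
$$\theta\varepsilon\le Cc_1,\qquad\theta\varepsilon^2\le Cc_1^2\delta^2/\ell.\tag{S4}$$

**Lemma 5 (The noise).** *Before failure, the matrix $D$ of Algorithm 1 exists and depends smoothly on $\Pi$ and $Q$. Moreover, $\|\sigma\|^2,\|\sigma'\|^2\le1+7\eta\le2$, and*
$$\|\Pi\sigma'\|^2\le\theta\varepsilon,\qquad\|\mathcal T\sigma'\|^2\le\theta,\qquad\|\mathcal T\sigma'\sigma^\top e_i\|_F^2\le\theta.$$

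*Proof.* Write $(I-\Pi)Q=I-\Phi$, where $\Phi=(I-Q)+\Pi Q$. Since $(I-Q)^2\preceq\mathcal K/\theta$,
$$\|\Phi^\top e_i\|_F\le\eta+\sqrt{2\varepsilon}\le2\eta.$$
Consider the linear map that sends a symmetric block-diagonal $D$ to the block-diagonal part of $(I-\Phi)D(I-\Phi)^\top$. In the operator norm on such matrices, it differs from the identity by at most $4\eta+4\eta^2\le5\eta$. So the preimage $D$ of $I$ exists, is smooth in $\Phi$, and satisfies $\|D-I\|\le7\eta$. This gives the bounds on $\sigma$ and $\sigma'$.

The next two bounds follow from $Q\mathcal KQ\preceq\theta I/4$. For the last, use $Q\mathcal KQ\preceq\mathcal K$ and $\sigma'\sigma^\top e_i=QD(e_i-\Phi^\top e_i)$ to obtain
$$\|\mathcal T\sigma'\sigma^\top e_i\|_F\le2\|\mathcal TQe_i\|_F+2\|\mathcal TQ\|\,\|\Phi^\top e_i\|_F\le4\sqrt\kappa\le\sqrt\theta.\qquad∎$$

### B.3 The drift

Let $S_\lambda$ be the component of $S$ in the $\lambda$-eigenspace of $\Lambda$. Let $y_\lambda$ be the value of $e^{-L}S_\lambda$ at the activation time $\tau=L/\lambda$. Taking the inverse on the active space, set
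$$v=-J_\tau^\top(J_\tau J_\tau^\top)^{-1}\sum_\lambda\mathbf 1\{1\le\lambda\tau\le2\}\Big(\frac\lambda{2N}\Big)^{1/2}e^{\lambda\tau}y_\lambda.$$
Since $|y_\lambda|\le e^{-L}N\sqrt M$ and there are at most $M$ eigenvalues,
$$\int|v|^2dt\le e^{4-2L}NM^2\le N^{-6}.\tag{S5}$$

Windows open and close, and eigenspaces become active, at deterministic times that accumulate only at $\tau=0$. Between these times the coefficients are bounded and locally Lipschitz, so the system has a unique solution. After a failure we set $\sigma=\sigma'=I$, $v=0$ and $\bar F=0$, and we stop the martingales $E$. In all cases the paths extend continuously to $\tau=0$.

## C Theoretical results

### C.1 Overview

We first show that a run that does not fail ends at a design, and that only the martingales $E$ can cause failure. We then bound their variances and control the resolvents. This shows that failure is unlikely, and the theorems follow from Itô's formula.

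### C.2 Exactness and conditioning

Each node has identity covariance, so
$$dS=-\Lambda S\,dt+(2N\Lambda)^{1/2}J(dW+v\,dt).$$
Before failure $J_\tau\sigma=0$. Hence, once $\lambda$ is active,
$$d(e^{-\lambda\tau}S_\lambda)=-\lambda y_\lambda\mathbf 1\{1\le\lambda\tau\le2\}\,dt.$$
It follows that $S_\lambda=0$ for $\tau\le1/\lambda$. *A run that does not fail therefore ends with $S=0$.*

Similarly, $dC_i=\sum_aX_{ia}(dW_{ia}+v_{ia}\,dt)$ in each window. By Lemma 4, (S5) and Cauchy–Schwarz, the drift contributes at most $N^{-5/2}\le\delta$ in norm to $B_\alpha$. Let $\Delta_\alpha(\tau)$ be the change in $B_\alpha$ since the window opened. Since $X=F^{b_0}+Z^{b_0}$, we have $\|\Delta_\alpha\|\le11\delta$ up to and including the time of failure.

**Lemma 6 (Conditioning).** *Up to and including the time of failure, $\|B_\alpha-I\|\le1/8$ for every open window, and $\|\mathsf A(B-I)\mathsf A\|\le1/4$.*

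*Proof.* For $\alpha=\infty$ we have $\|B_\infty-I\|\le12\delta$.

Now fix $\alpha=(k,n)$ and write $z=z_\alpha$. Define the predecessor of $(k,n)$ to be $(k,n+1)$ if $n$ is odd and $(k+1,n/2+1)$ if $n$ is even. A predecessor closes when its successor opens, and its horizon is at least as large. Iterating gives a chain $\alpha,\alpha_1,\alpha_2,\dots$ with at most two windows per level. The chain ends at $T$ because $T$ is a power of two.

Write $z_m$ for the horizon of $\alpha_m$ and $\Delta_m$ for its full increment. Telescoping gives
$$B_\alpha(\tau)=\mathcal P_{T-z}B(T)+\Delta_\alpha(\tau)+\sum_{m\ge1}\mathcal P_{z_m-z}\Delta_m.$$
The first term is within $\delta$ of $I$, since $T-z\ge T/n_0$. The windows of level below $k+K$ contribute at most $22K\delta$.

A window of level $j\ge k+K$ has $z_m\ge2^j\ge2z$. By Lemma 4(3), replacing $\mathcal P_{z_m-z}$ by $\mathcal P_{z_m}$ changes its term by at most $4\ell n_02^{k-j}\cdot11\delta$. These errors sum to at most $88\delta$. After the replacement, these terms add up to a value of $\Delta_\infty$. Altogether $\|B_\alpha-I\|\le CK\delta=Cc_0\le1/8$.

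Finally, every $\tau\in(0,T]$ lies in a window with $n>n_0/2$, and there $h\le4\tau/n_0$. Put $Y=\mathsf A(B-I)\mathsf A$. Then $\mathcal P_hY=\mathsf A(B_\alpha-I)\mathsf A$. Lemma 4(2) gives $\|Y-\mathcal P_hY\|\le(16L/n_0)\|Y\|\le\|Y\|/2$. Hence $\|Y\|\le1/4$. ∎

### C.3 Variance bounds

**Lemma 7 (Variances).** *In any window, up to failure, and for both values of $b$,*
$$\int\sum_{i,a}Z_{ia}^2\,dt\preceq3bI,\qquad\int\sum_{i,a}F_{ia}^2\,dt\preceq C(\varepsilon+b_0)I,\qquad V:=\int\sum_{i,a}\bar F_{ia}R^2\bar F_{ia}\,dt\preceq\tfrac18I.$$

*Proof.* Put $Y_i=(b+C_i)^{-1}$, so that $b\Gamma_i=b-b^2Y_i$ and $Z_{ia}=b^2Y_iX_{ia}Y_i$. Itô's formula gives
$$d(b\Gamma_i)=\sum_aZ_{ia}(dW_{ia}+v_{ia}\,dt)-U_i\,dt,\qquad U_i=b^2\sum_aY_iX_{ia}Y_iX_{ia}Y_i.$$
Sum over $i$ and integrate. We have $0\preceq\sum_ib\Gamma_i\preceq B_\alpha\preceq2I$. The martingale part has norm at most $15\delta$, because $Z^{b_1}=Z^{b_0}+F^{b_0}-F^{b_1}$. The drift part has norm at most $\delta$. Hence $\int\sum_iU_i\,dt\preceq3I$. Since $Y_i^2\preceq Y_i/b$, we have $\sum_aZ_{ia}^2\preceq bU_i$, which proves the first claim.

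Next, $\Gamma_i^2\preceq C_i/b$ gives
$$\int\sum_ir\,\Gamma_i^2\,dt\preceq(2\varepsilon^2/b)I.\tag{S6}$$
For $b=b_1$ we have $\|\Gamma_i\|\le1/9$. The decomposition $X=Z+\Gamma X+X'\Gamma$ then yields $X^2\preceq3Z^2+X^2/27+3\|X\|_F^2\Gamma^2$. Therefore
$$\int\sum_{i,a}X_{ia}^2\,dt\preceq4(24\varepsilon+\varepsilon/4)I\preceq100\,\varepsilon I.$$
The second claim follows from $F^2\preceq2X^2+2Z^2$.

Whenever $\chi_i>0$, the identity $RF=(R\Gamma)X+(RX')\Gamma$ gives
$$\sum_aF_{ia}R^2F_{ia}\preceq200\Big(\sum_aX_{ia}^2+r\Gamma_i^2\Big).$$
With (S6), we obtain $V\preceq200\,\delta^{-2}(100\varepsilon+2\varepsilon^2/b)I\preceq Cc_1I$. ∎

**Lemma 8 (Barrier).** *For every resolvent, $\int\sum_{i,a}\bar F_{ia}\,dW'_{ia}\succeq-2I$ at all times.*

*Proof.* Let $P'=\sigma'\sigma'^\top$, and let $j,k$ range over the pairs $(i,a)$. While $R$ is invertible, (S3) and Itô's formula give
$$R^{-1}=I+\int\sum_j\bar F_j\,dW'_j+\int\sum_{j,k}P'_{jk}\bar F_jR\bar F_k\,dt.$$
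The right side is pathwise bounded on compact time intervals, so $R$ never becomes singular. Thus $R\succ0$ throughout. By (S1) and $2R\preceq I+R^2$, the last integral is at most $\int\sum_j\bar F_j^2\,dt+V$. By Lemma 7 this is at most $I$. The claim follows from $R^{-1}\succ0$. ∎

### C.4 The resolvent on vectors associated with one node

The next lemma is the central estimate. Its test vector may depend on the entire path of one node.

**Lemma 9 (Test vectors).** *Fix a resolvent $R$ and a node $i$. Let $u$ be a unit vector that is a measurable function of the path of $x_i$. Then $\mathbb P\{\sup|Ru|>3\}\le N^{-40}$.*

*Proof.* Put $w=\theta r/\delta^2$. By Lemma 4 and (S4), $\nu:=\int w\,dt\le Cc_1^2/\ell$.

**Step 1: Splitting the noise.** Let $\sigma_i=e_i^\top\sigma$. Then $p=\sigma_i^\top\sigma_i$ is an orthogonal projection, and $W_i=\int\sigma_i\,d\Xi$ is a standard Brownian motion. Decompose
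$$dW'=\sigma'\sigma_i^\top dW_i+\sigma'(I-p)\,d\Xi,$$
and correspondingly write $R=I+R^\parallel+R^\perp$ in (S3). By Lemma 5, the Frobenius quadratic variation of $R^\parallel$ grows at rate at most $w$. For any matrix $Y$, the rates of $\langle Y,dR^\parallel\rangle_F$ and $\langle Y,dR^\perp\rangle_F$ are at most $\|Y\|_F^2w$.

Put $\Omega=2I-8V$. By Lemma 7, $I\preceq\Omega\preceq2I$.

**Step 2: The node's own noise.** Consider
$$a=\operatorname{tr}(R^\parallel\Omega R^\parallel)+8\int\operatorname{tr}(R^\parallel\,dV\,R^\parallel).$$
The $dV$ terms cancel in $da$. So $a$ has drift at most $2w$, and its martingale part has quadratic variation at rate at most $8aw$. To reach $a=1$, that martingale must reach $1/2$ with quadratic variation at most $8\nu$. Hence
$$\mathbb P\{\sup a\ge1\}\le e^{-1/(64\nu)}.$$

**Step 3: Conditioning on the node's path.** The path of $x_i$ is a function of $\beta=W_i+\int v_i\,dt$. Enlarge the probability space by an independent $d$-dimensional Brownian motion $\beta''$, and put
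$$d\beta'=(I-p)\,d\Xi+\sigma_i^\top d\beta''.$$
Then $(W_i,\beta')$ is a standard Brownian motion, and $R^\perp$ is a stochastic integral against $\beta'$.

By Girsanov's theorem and (S5), there is an equivalent measure $\widetilde{\mathbb P}$ under which $(\beta,\beta')$ is a standard Brownian motion. It satisfies $\mathbb P(\mathcal A)\le2\widetilde{\mathbb P}(\mathcal A)^{1/2}$ for every event $\mathcal A$. Under $\widetilde{\mathbb P}$, the process $\beta'$ remains a Brownian motion when the whole path of $\beta$ is revealed at the start. In that enlarged filtration $u$ is known initially, and $y=u+R^\perp u$ is a local martingale.

**Step 4: The remaining noise.** The noise driving $y$ has covariance at most $2I$. Since $Ru=y+R^\parallel u$, the second-order Itô term of $y^\top\Omega y$ is at most
$$4(Ru)^\top dV\,(Ru)\le8y^\top dV\,y+8\operatorname{tr}(R^\parallel\,dV\,R^\parallel).$$
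The first term on the right is cancelled by $d\Omega=-8\,dV$. Therefore
$$y^\top\Omega y\le2+a+\mathcal M,$$
where $\mathcal M$ is a local martingale whose quadratic variation grows at rate at most $8(y^\top\Omega y)w$.

If $a$ stays below $1$ and $y^\top\Omega y$ reaches $4$, then $\mathcal M$ reaches $1$ with quadratic variation at most $32\nu$. This has $\widetilde{\mathbb P}$-probability at most $e^{-1/(64\nu)}$.

Outside the exceptional events of Steps 2 and 4, $|Ru|\le|y|+\|R^\parallel\|_F\le3$. Their total $\mathbb P$-probability is at most $3e^{-1/(128\nu)}\le N^{-40}$ when $c_1$ is small. ∎

**Corollary 10 (Inactive cutoff).** *For each resolvent, node and fixed time, the probability that the run has not yet failed and $\chi_i<1$ is at most $N^{-36}$.*

*Proof.* Apply Lemma 9 to the following vectors, each a function of $x_i$ at the given time:

- the normalized nonzero columns of the $X_{ia}$ and $X'_{ia}$;
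- an orthonormal eigenbasis of $\Gamma_i$;
- a $1/2$-net, of size at most $5^k$, of the unit sphere in the span of the top $k=\min\{M,\lceil\ell\rceil\}$ eigenvectors of $\Gamma_i$.

There are at most $N^4$ such vectors. Suppose that $|Ru|\le3$ for all of them. Then the last two quantities in the definition of $m_i$ are at most $3$, and $R$ has norm at most $6$ on the top eigenspace.

The squares of the remaining eigenvalues of $\Gamma_i$ sum to at most
$$(\operatorname{tr}\Gamma_i)^2/\ell\le\varepsilon^2/(b^2\ell)\le1.$$
Hence $\|R\Gamma_i\|\le6+3$. Thus $m_i\le9$ and $\chi_i=1$. ∎

### C.5 The probability of failure

**Proposition 11 (Success).** *A run fails with probability at most $N^{-2}$.*

*Proof.* By Lemma 6, failure requires one of the martingales $E$ to reach norm $5\delta$. Fix a window.

By (S1) and Lemma 7, $\langle E_\alpha^\flat\rangle\preceq6b_0I$. So (S2) shows that $E_\alpha^\flat$ reaches norm $5\delta$ with probability at most $N^{-30}$.

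For each $b$ and each sign $s$, write
$$sE_\alpha^b=\delta\int\sum\bar F_{ia}\,dW'_{ia}+s\int\sum(1-\chi_i)F_{ia}\,dW'_{ia}-s\int\sum F_{ia}(\Pi\,dW')_{ia}.$$
We treat the three terms in turn.

- The first is at least $-2\delta I$, by Lemma 8.
- The second has expected squared Frobenius norm at most $2N\cdot N^{-36}\varepsilon^2$, by Corollary 10. By Doob's inequality, it reaches norm $\delta$ with probability at most $N^{-30}$.
- The third has quadratic variation at most $C\theta\varepsilon(\varepsilon+b_0)I\preceq Cc_1(\delta^2/\ell)I$, by Lemmas 5 and 7, (S1) and (S4). By (S2), it reaches norm $\delta$ with probability at most $N^{-30}$.

Outside these events, $sE_\alpha^b\succeq-4\delta I$ for both signs. So a given window causes failure with probability at most $N^{-20}$.

There are infinitely many windows, but most carry almost no variance. Put $\pi_\alpha=\int_{I_\alpha}r(\tau-z_\alpha)\,d\tau$. In a window of level $k$, the smoothing time $h$ runs over $(2^k,2^{k+1}]$. Hence
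$$\sum_\alpha\pi_\alpha\le(n_0+1)\varepsilon^2\le1.$$
At most $N^{10}$ windows have $\pi_\alpha\ge N^{-10}$, and together they contribute at most $N^{-10}$.

In any window, each of the three martingales has Frobenius quadratic variation at most $2N\pi_\alpha$. The fourth-moment Burkholder inequality bounds the probability that the window causes failure by $C(N\pi_\alpha/\delta^2)^2$. Summed over the windows with $\pi_\alpha<N^{-10}$, this is at most $CN^{-4}$. ∎

### C.6 Proofs of the main results

The output of Algorithm 1 is distributed as $(\gamma x_i)_i$ at $\tau=0$, conditionally on success. It is exact by Section C.2 and the invariance of $\mathcal V$. Each node has law $\mu$ because $\gamma$ is Haar distributed. By Proposition 11, conditioning on success increases nonnegative expectations by a factor of at most $(1-N^{-2})^{-1}$.

**Proof of Theorem 1.** By exactness we may replace $f$ by $f-f_{\mathcal V}$, so that $\mu(f)=0$. Since the nodes have law $\mu$, it suffices by density to treat smooth $f$ of mean zero.

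Put $f^\gamma(x)=f(\gamma x)$. For the unconditioned process, Itô's formula gives
$$\sum_if^\gamma(x_i)\Big|_{\tau=0}=\sum_iP_Tf^\gamma(x_i)\Big|_{\tau=T}+\int\sum_i\nabla P_\tau f^\gamma(x_i)\cdot(dW_i+v_i\,dt).$$
For every $x$, the average of $|\nabla P_\tau f^\gamma(x)|^2$ over $\gamma$ equals $\|\nabla P_\tau f\|_2^2$. The integral of this quantity over $\tau$ is at most $\|f\|_2^2$.

Using the choice of $T$, Lemma 5 and (S5), the $L^2$ norm of the left side is therefore at most
$$\Big(N^{-1}+\sqrt{(1+7\eta)N}+N^{-5/2}\Big)\|f\|_2.$$
Squaring, conditioning on success and using $\eta\ge N^{-1/2}$ gives $\operatorname{Var}\widehat\mu(f)\le(1+8\eta)\|f\|_2^2/N$. ∎

**Proof of Theorem 3.** We use a heat-flow argument in the style of Carlen, Lieb and Loss (2004). Let $q=1/(1+8\eta)$, let $g$ be smooth, and put $\Psi=\sum_i\log P_\tau e^g(x_i)$. Then
$$d\Psi=\nabla\Psi\cdot(dW+v\,dt)-\tfrac12|\nabla\Psi|^2dt.$$
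The covariance of $W$ is at most $(1+7\eta)I$, and $1-q(1+7\eta)=q\eta$. So the drift of $e^{q\Psi}$, divided by $e^{q\Psi}$, is at most
$$q\,\nabla\Psi\cdot v-\tfrac12q^2\eta\,|\nabla\Psi|^2\le\frac{|v|^2}{2\eta}.$$
By (S5) and the choice of $T$,
$$\mathbb E\exp\Big\{q\sum_ig(x_i)\Big\}\le e^{N^{-6}/(2\eta)}\Big\{(1+N^{-3})\int e^g\,d\mu\Big\}^{qN}.$$
The right side is unchanged when $g$ is translated by $\gamma$. After conditioning on success, the total prefactor is at most $1+1/N$. Bounded almost-everywhere approximation extends the inequality to bounded measurable $g$, because each output node has law $\mu$. ∎

**Proof of Proposition 2.** Partition $\mathcal X$ into $k$ sets of measure $1/k$, and let $f$ take independent uniform signs on them. Averaged over the signs, $\mathbb E\,\widehat\mu(f)^2\ge1/N$ and $\mu(f)^2=1/k$. Some choice of signs therefore has $\operatorname{Var}\widehat\mu(f)\ge1/N-1/k$, while $\|f-f_{\mathcal V}\|_2\le1$. Letting $k\to\infty$ gives $a\ge1$. ∎
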